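\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\s}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\so}{\mathfrak{so}}
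\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Einstein Lie-Yamaguti algebras]{Einstein Lie-Yamaguti algebras and the classification of standard homogeneous Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C25, 53C30; Secondary 17A30, 17B20}
\keywords{Lie-Yamaguti algebra, standard metric, Einstein manifold, Casimir operator, Markov equation}

\begin{abstract}
The Killing form of a compact semisimple Lie group $G$ induces the standard metric on each homogeneous space $G/H$. This metric is Einstein exactly when a Casimir operator acts as a scalar on the associated Lie-Yamaguti algebra, as it does on the irreducible ones. Wang and Ziller classified these spaces for simple $G$ in 1985.

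Here the classification is completed for arbitrary $G$. The indecomposable spaces with $G$ not simple are obtained by gluing explicit blocks along a single simple subgroup, subject to one linear equation. There are six infinite families of blocks, one of them indexed by the Markov triples, and nineteen sporadic blocks.
\end{abstract}

\maketitle

\section{Introduction}

Consider a compact connected semisimple Lie group $G$ acting almost effectively on $M=G/H$, and let $\h\subset\g$ be the Lie algebras. Write $B=B_\g$ for the negative of the Killing form, and $\m$ for the orthogonal complement of $\h$. The restriction of $B$ to $\m$ defines the \emph{standard metric} of $M$. The torsion and curvature of the canonical connection are, up to sign, the products
\begin{equation}\label{eq:products}
x\cdot y=[x,y]_\m,\qquad [x,y,z]=\bigl[[x,y]_\h,z\bigr],
\end{equation}
which make $\m$ a \emph{Lie-Yamaguti algebra}, or LY-algebra \cite{Yam,KW}.

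Let $C=-\sum_a(\ad e_a)^2|_\m$, where $\{e_a\}$ is a $B$-orthonormal basis of $\h$. The Ricci tensor of the standard metric is
\begin{equation}\label{eq:ricci}
\Ric(x,y)=\tfrac14B(x,y)+\tfrac12B(Cx,y)
\end{equation}
(see \cite[Chapter 1]{WZ}). The Einstein condition is therefore algebraic.

\begin{definition}
A \emph{standard pair} $(\g,\h)$ consists of a compact semisimple Lie algebra $\g$ and a subalgebra $\h$ containing no nonzero ideal of $\g$. It is \emph{indecomposable} if it is not a direct sum of two nonzero standard pairs. The pair, and its LY-algebra $\m=\h^\perp$, are called \emph{Einstein} if $C$ is a scalar.
\end{definition}

The first examples are those with $\m$ irreducible under $\h$. They correspond to the irreducible symmetric spaces of compact type and to the isotropy irreducible spaces of Manturov, Wolf and Kr\"amer (see \cite{Wolf}). Benito, Elduque and Mart\'{\i}n-Herce \cite{BEM1,BEM2} classified the irreducible LY-algebras over algebraically closed fields of characteristic zero, and explained the list by means of other nonassociative systems. Beyond the irreducible case, Wang and Ziller \cite{WZ} determined all the Einstein pairs with $\g$ simple.

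For $\g$ not simple the problem has remained open; see \cite[\S 4.14]{NRS} and the introductions of \cite{GL,LW}. The Ledger--Obata spaces $S^\ell/\Delta S$ are classical examples. Rodionov \cite{Rod} studied the case of simple $\h$, and Nikonorov and Rodionov \cite{NR} produced examples from solutions of Diophantine equations. The closest result to the present one is due to Nikonorov \cite[Theorems 6 and 7]{Nik} (see the account in \cite{GL}). He assumes that $\h$ is semisimple and that its projection to each simple ideal of $\g$ is either onto or a sum of two simple ideals. Under these hypotheses he shows that just one simple ideal of $\h$ is embedded diagonally, and he lists the resulting spaces.

In this paper the problem is solved without any hypothesis on $\h$ (Theorem \ref{th:main}). Apart from six explicit mixed cases, the indecomposable Einstein pairs with $\g$ not simple turn out to be the Ledger--Obata pairs and the pairs
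\[
\g=\fl^{\,k}\oplus\s^{\,\ell},\qquad \h=\Delta\s\oplus\p^{\,k},\qquad kb+\ell=N,
\]
where $\s\oplus\p\subset\fl$ and the rational numbers $b$, $N$ are taken from Tables \ref{ta:families} and \ref{ta:sporadic}. Together with \cite{WZ}, this classifies the standard homogeneous Einstein manifolds. The entries satisfying Nikonorov's hypotheses are not new. The spaces attached to Markov triples, and five of the six mixed cases, are among those that do not seem to have been noticed before.

\medskip

The following conventions are in force. Lie algebras are real and compact unless they are explicitly complexified. The dual Coxeter number $h^\vee$ equals $n$, $n-2$, $n+1$ for $\su(n)$, $\so(n)$ ($n\ge5$), $\fsp(n)$, and $4,9,12,18,30$ for $G_2,F_4,E_6,E_7,E_8$. A simple algebra $\fl$ carries the inner product $(\,,)=B_\fl/2h^\vee(\fl)$, for which long roots have squared length $2$. Its Casimir operator acts on the irreducible module of highest weight $\lambda$ as $c(\lambda)=(\lambda,\lambda+2\rho)$.

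For a subalgebra $\fa\subseteq\fl$, let $C_\fa=-\sum e_a^2$ be the Casimir operator of $\fa$ relative to the inner product of $\fl$. If $\fa$ is simple, of Dynkin index $j$ in $\fl$, then $C_\fa$ has eigenvalues $c(\lambda)/j$, and
\[
B_\fl|_\fa=b_\fa B_\fa,\qquad b_\fa=j\,h^\vee(\fl)/h^\vee(\fa).
\]

The next elementary fact shows that the problem is intrinsic to $\m$. Its first assertion is a variant of \cite[Proposition 1.3]{BEM1}.

\begin{proposition}\label{pr:dictionary}
Let $(\g,\h)$ be a standard pair. Then $\g$ is the standard enveloping Lie algebra of $\m$, and $\h$ is its algebra of inner derivations. The LY-algebra $\m$ is simple if and only if the pair is indecomposable. Moreover, $B(Cx,y)=\tr(z\mapsto[x,z,y])$ for $x,y\in\m$.
\end{proposition}

\begin{proof}
The orthogonal complement of the ideal $\m+[\m,\m]$, and the kernel of the action of $\h$ on $\m$, are ideals of $\g$ inside $\h$. So both vanish, which gives the first assertion. An ideal $\m'$ of $\m$ yields the ideal $[\m',\m]_\h\oplus\m'$ of $\g$, and this ideal and its orthogonal complement split the pair. Conversely, a splitting of the pair splits $\m$. Finally, for an orthonormal basis $\{z_j\}$ of $\m$,
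\[
B(Cx,y)=\sum_{a,j}B(e_a,[x,z_j])B(e_a,[y,z_j])=\sum_jB([x,z_j,y],z_j).\qedhere
\]
\end{proof}

Section 2 reduces the problem to certain subalgebras of simple Lie algebras, called blocks, and proves that their diagonally embedded ideals have Dynkin index one. Section 3 constructs blocks and glues them. Section 4 shows that nothing else occurs. The classification in \cite{WZ} is not used in the proofs.

\section{Einstein Lie-Yamaguti algebras. Initial classification}

Let $\fl$ be simple, with $h=h^\vee(\fl)$. Let $\fk=\s\oplus\p$ be a proper subalgebra, written as a direct sum of ideals with $\s$ semisimple and nonzero, and put $\n=\fk^\perp$. Given $N>0$, define
\begin{equation}\label{eq:omega}
\kappa=\frac{2h}{N},\qquad t_\fa=\frac{b_\fa}{N},\qquad \Omega=C_\p+\sum_\fa t_\fa C_\fa ,
\end{equation}
where $\fa$ runs over the simple ideals of $\s$. Then $\Omega/2h$ is the Casimir operator of $\fk$ relative to the inner product $NB_\s\perp B_\fl|_\p$. In particular, $\Omega$ acts as $\kappa$ on $\s$.

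\begin{definition}
The triple $(\fl,\s,\p)$ is a \emph{block of level $N$} if $t_\fa<1$ for every $\fa$, and $\Omega$ acts as $\kappa$ on $\n$.
\end{definition}

Since $\kappa>0$, the centralizer of $\fk$ in a block is contained in $\fk$.

Now let $(\g,\h)$ be a standard pair, and let $\g=\g_1\oplus\dots\oplus\g_r$ be the decomposition into simple ideals, with projections $\pi_i$. A simple ideal of $\h$ is \emph{shared} if it has nonzero projection to at least two of the $\g_i$. The following reduction is in the spirit of the Casimir computations in \cite{WZ,NR,Nik}.

\begin{theorem}\label{th:reduction}
Let $(\g,\h)$ be an indecomposable standard pair with $r\ge2$. Let $\s$ be the sum of the shared ideals, and let $\p_i=\h\cap\g_i$. The pair is Einstein if and only if, for some $N>0$:
\begin{enumerate}
\item[(i)] $\h=\s\oplus\p_1\oplus\dots\oplus\p_r$;
\item[(ii)] $B_\g|_\fa=NB_\fa$ for every shared ideal $\fa$;
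\item[(iii)] for each $i$, either $\pi_i(\s)=\g_i$ or $(\g_i,\pi_i(\s),\p_i)$ is a block of level $N$.
\end{enumerate}
In this case $C=1/N$.
\end{theorem}

\begin{proof}
Suppose that the pair is Einstein. Indecomposability gives $\h\ne0$, so $C=1/N$ with $N>0$, and the centralizer of $\h$ lies in $\h$. If $z$ is central in $\h$, each $\pi_i(z)$ centralizes $\h$ and so belongs to $\p_i$. This proves (i).

It remains to see that, given (i), the equality $C=1/N$ is equivalent to (ii) and (iii). Each $\pi_i(\s)$ is nonzero, since otherwise $(\g_i,\p_i)$ would split off. Let $\n_i$ be the orthogonal complement of $\pi_i(\h)=\pi_i(\s)\oplus\p_i$ in $\g_i$. For a shared ideal $\fa$, let $\m_\fa$ be the orthogonal complement of $\fa$ in $\bigoplus_i\pi_i(\fa)$. Then
\[
\m=\bigoplus_\fa\m_\fa\oplus\bigoplus_i\n_i .
\]
The $\h$-module $\m_\fa$ is a nonzero sum of copies of $\fa$, so $C=1/N$ on all the $\m_\fa$ if and only if (ii) holds. In that case $N$ is the sum of the numbers $b_{\pi_i(\fa)}$ over the nonzero projections of $\fa$, so it exceeds each of them. Also, $C$ then acts on $\n_i$ as the Casimir operator of $\pi_i(\h)$ for $NB_{\pi_i(\s)}\perp B_{\g_i}|_{\p_i}$. Hence $C=1/N$ on all the $\n_i$ if and only if (iii) holds.
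\end{proof}

At this point a block might involve several shared ideals, and the blocks might be linked along a complicated graph. The first step in ruling this out is a bound on highest weights.

\begin{lemma}\label{le:small}
Let $\fa$ be simple with highest root $\theta$, and let $\lambda\ne0$ be a dominant weight with $c(\lambda)\le2h^\vee$. Then either $\lambda=\theta$, or $(\lambda,\theta)=1$ and $c(\lambda)<2h^\vee$.
\end{lemma}

\begin{proof}
The positive roots not orthogonal to $\theta$ add up to $(h^\vee-1)\theta$. With $a=(\lambda,\theta)$, this gives $c(\lambda)\ge a^2/2+(h^\vee-1)a$, and equality requires $\lambda\in\R\theta$. So $a\ge2$ forces $\lambda=\theta$. For $a=1$ the values of $c(\lambda)$ are
\[
\su(n):\ \frac{i(n-i)(n+1)}n,\qquad \fsp(n):\ \frac{i(2n+2-i)}2\ \ (i\le n),\qquad \so(n):\ n-1,\ \frac{n(n-1)}8,
\]
and $4$, $12$, $52/3$, $57/2$ for $G_2$, $F_4$, $E_6$, $E_7$. None equals $2h^\vee$. Indeed, in the classical cases equality would mean, in the order listed, $n+1\mid2$, $(i-2)(2n-i)=4$, $n=3$ or $n^2-17n+32=0$.
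\end{proof}

\begin{theorem}\label{th:index}
Let $(\fl,\s,\p)$ be a block, $\fa$ a simple ideal of $\s$, and $\fk'$ the ideal of $\fk$ complementary to $\fa$. Then $\fa$ has Dynkin index one in $\fl$, and the centralizer of $\fk'$ in $\fl$ is contained in $\fk$. In particular, $\kappa=2h^\vee(\fa)t_\fa$.
\end{theorem}

\begin{proof}
Write $\Omega=t_\fa C_\fa+\Omega'$. The operator $\Omega'$ is positive semidefinite, and its kernel is the centralizer of $\fk'$. On an $\fa$-constituent of highest weight $\lambda$, the operator $t_\fa C_\fa$ acts as $\kappa\,c(\lambda)/2h^\vee(\fa)$. So Lemma \ref{le:small} applies to all the nontrivial constituents of $\fl^\C$. It shows that the centralizer of $\fk'$ is $Z(\fk)\oplus\fe$, where $\fe$ is the sum of all the copies of the adjoint module $\fa$ in $\fl$. Since $Z(\fk)$ is central in this centralizer, its orthogonal complement $\fe$ is a subalgebra. Let $\mu$ be the multiplicity of $\fa$ in $\fe$.

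Fix a Cartan subalgebra $\fc$ of $\fa$, and let $\fe_0$ be its centralizer in $\fe$. As a module for the Weyl group of $\fa$, the algebra $\fe_0$ is $\fc^{\mu}$. A Coxeter element therefore acts on it as an automorphism of finite order without nonzero fixed points. A nonzero semisimple Lie algebra has no such automorphism \cite{BM}. Hence $\fe_0$ is abelian, and it is a Cartan subalgebra of $\fe$.

Grade $\fl^\C=\fl_{-2}\oplus\dots\oplus\fl_2$ by the eigenvalues of the coroot $\theta^\vee$ of $\fa$. By Lemma \ref{le:small}, $\fl_2$ is the $\theta$-weight space of $\fe^\C$. It is thus the sum of the root spaces of $\mu$ roots $\theta_1,\dots,\theta_\mu$ of $\fe^\C$. No $\theta_i\pm\theta_j$ is a root, since it restricts to $2\theta$ or $0$ on $\fc$. So $\fl_{-2}\oplus[\fl_{-2},\fl_2]\oplus\fl_2$ is a direct sum of $\mu$ copies of $\fsl_2(\C)$. The algebra $\fl_0$ acts on it by derivations, and hence preserves each copy. But the top component of a $\mathbb Z$-graded simple Lie algebra is irreducible under the zero component. Therefore $\mu=1$.

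It follows that $\fe=\fa$. Moreover, $\fl_2$ is a highest root space of $\fl^\C$ and $\theta^\vee$ is its coroot, so the index is one.
\end{proof}

Theorem \ref{th:reduction} divides the simple Einstein LY-algebras with non-simple enveloping algebra into three types:
\[
\begin{array}{ll}
\textsc{Diagonal type:}&\text{no block occurs,}\\
\textsc{Pure type:}&\text{blocks occur, and they are all isomorphic,}\\
\textsc{Mixed type:}&\text{two non-isomorphic blocks occur.}
\end{array}
\]

\section{Examples of Einstein LY-algebras}

In all the examples $\s$ is simple and of index one. Writing $b=b_\s$ and $t=t_\s$, one has
\[
b=h^\vee(\fl)/h^\vee(\s),\qquad \kappa=2h^\vee(\s)t,\qquad N=b/t .
\]
The blocks are collected in Tables \ref{ta:families} and \ref{ta:sporadic}. The last column of Table \ref{ta:sporadic} lists the $k\ge1$ for which $N-kb$ is a nonnegative integer.

\begin{table}[ht]
\small
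\renewcommand{\arraystretch}{1.5}
\[
\begin{array}{r|lll|cc|l}
&\fl&\s&\p&b&t=b/N&\\ \hline
1&\su(n+m)&\su(n)&\fu(m)&\frac{n+m}{n}&\frac{mn+1}{n^2+1}&1\le m<n\\
2&\so(n+m)&\so(n)&\so(m)&\frac{n+m-2}{n-2}&\frac{m-1}{n-3}&2\le m\le n-3\\
3&\fsp(n+m)&\fsp(n)&\fsp(m)&\frac{n+m+1}{n+1}&\frac{2m+1}{2n+3}&1\le m\le n\\
4&\so(2n)&\su(n)&\fu(1)&\frac{2n-2}{n}&\frac2{n+2}&n\ge5\\
5&\so(4n)&\fsp(n)&\fsp(1)&\frac{4n-2}{n+1}&\frac2n&n\ge3\\
6&\su(n+pq)&\su(n)&\fu(1)\oplus\su(p)\oplus\su(q)&\frac{n+pq}{n}&1-\frac{n}{pq}&n^2+p^2+q^2=npq
\end{array}
\]
\caption{Infinite families of blocks}\label{ta:families}
\end{table}

\begin{table}[ht]
\small
\renewcommand{\arraystretch}{1.1}
\[
\begin{array}{r|lll|cc|l}
&\fl&\s&\p&b&N&k\\ \hline
7&\su(6)&\su(3)&\fu(1)\oplus\so(3)&2&4&1,2\\
8&\su(8)&\su(2)&\fu(1)\oplus\su(3)&4&5&1\\
9&\su(14)&\su(8)&\fu(1)\oplus\su(3)&7/4&35/4&1,5\\
10&\su(20)&\su(5)&\fu(1)\oplus\su(6)&4&8&1,2\\
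11&\su(24)&\su(3)&\fu(1)\oplus\su(7)&8&10&1\\
12&\su(33)&\su(12)&\fu(1)\oplus\su(7)&11/4&55/4&1,5\\
13&\su(36)&\su(9)&\fu(1)\oplus E_6&4&12&1,2,3\\
14&\so(8)&\su(3)&\fu(1)^2&2&5&1,2\\ \hline
15&F_4&G_2&\su(2)&9/4&6&\text{none}\\
16&E_6&G_2&\su(3)&3&4&1\\
17&E_6&\so(8)&\fu(1)^2&2&10&1,2,3,4,5\\
18&E_6&\so(10)&\fu(1)&3/2&19/2&1,3,5\\
19&E_7&\so(8)&\su(2)^3&3&5&1\\
20&E_7&F_4&\su(2)&2&9&1,2,3,4\\
21&E_7&\so(12)&\su(2)&9/5&21/5&\text{none}\\
22&E_7&E_6&\fu(1)&3/2&15&2,4,6,8,10\\
23&E_8&F_4&G_2&10/3&5&\text{none}\\
24&E_8&E_6&\su(3)&5/2&25/4&\text{none}\\
25&E_8&E_7&\su(2)&5/3&25/3&2,5
\end{array}
\]
\caption{Sporadic blocks}\label{ta:sporadic}
\end{table}

\subsection{Classical examples}\label{ss:classical}

Let $V$ be a Hermitian space over $\F=\R$, $\C$ or $\HH$, and let $\fu(V)$ be the algebra of skew-Hermitian operators. Take $\fl=\so(V)$ with $\dim V\ge7$, $\su(V)$ or $\fsp(V)$ respectively. In each case $(x,y)=-\frac12\tr_\R(xy)$. For $\F=\C$ the scalars $\R i$ will be adjoined to $\p$ and $\fk$, with this same inner product. This does not change the action of $\Omega$ on $\fl$.

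If $V=V_1\perp V_2$ and $\fk=\fk_1\oplus\fk_2$, with $\fk_j\subseteq\fu(V_j)$ irreducible, then $\Omega$ is a scalar $\gamma_j$ on $V_j$. It acts as $\gamma_1+\gamma_2$ on $\Hom_\F(V_2,V_1)\subseteq\n$. The following choices of $\fk_1\supseteq\s$ will be used, with $\varepsilon=\gamma_1-\kappa/2$:
\begin{equation}\label{eq:five}
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|c|l|l|l|l|l}
&\F&V_1&\fk_1&\s&\kappa&\varepsilon\\ \hline
\text{(H)}&\HH&\HH^n,\ n\ge1&\fsp(n)&\fsp(n)&2(n+1)t&-t/2\\
\text{(C)}&\C&\C^n,\ n\ge2&\fu(n)&\su(n)&2nt&(1-t)/n\\
\text{(R1)}&\R&\R^n,\ n\ge5&\so(n)&\so(n)&2(n-2)t&t\\
\text{(R2)}&\R&\C^n,\ n\ge2&\fu(n)&\su(n)&2nt&(1-t)/n\\
\text{(R3)}&\R&\HH^n,\ n\ge2&\fsp(n)\oplus\fsp(1)&\fsp(n)&2(n+1)t&\frac3{2n}-\frac t2
\end{array}
\end{equation}

\begin{example}\label{ex:one}
In case (R2), the complement of $\fk_1$ in $\so(V_1)$ is $\Lambda^2\C^n$, and $\Omega$ acts on it as $2t(n-2)(n+1)/n+4/n$. In case (R3), the complexified complement is $\Lambda_0^2\C^{2n}\otimes S^2\C^2$. Here $\fsp(1)$ has index $n$, and $\Omega$ acts as $2nt+4/n$. These eigenvalues equal $\kappa$ exactly when
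\begin{equation}\label{eq:R23}
\text{(R2):}\ \ t=\frac2{n+2},\ \ \varepsilon=\frac1{n+2};\qquad\quad
\text{(R3):}\ \ t=\frac2n,\ \ \varepsilon=\frac1{2n}.
\end{equation}
For $V=V_1$ this gives rows 4 and 5. By triality, the block $\fu(4)\subset\so(8)$ is row 2 with $(n,m)=(6,2)$.
\end{example}

\begin{example}\label{ex:two}
Take $\fk_1$ from \eqref{eq:five}, subject to \eqref{eq:R23}, and $\fk_2=\fu(V_2)$ with $\dim_\F V_2=m$. The condition $\kappa/2-\varepsilon=\gamma_2$ reads, in the five cases,
\begin{gather*}
(n+\tfrac32)t=m+\tfrac12,\qquad nt-\frac{1-t}n=m,\qquad (n-3)t=m-1,\\
\frac{2n-1}{n+2}=m-1,\qquad 2+\frac3{2n}=m-1 .
\end{gather*}
With $0<t<1$, the first three equations give rows 3, 1 and 2. The fourth has the single solution $(n,m)=(3,2)$, which is row 14. The fifth has no solution.
\end{example}

\begin{example}\label{ex:three}
Take $\fk_1$ as in (C), $V_2=\C^m$, and $\fk_2=\fu(1)\oplus\ff$. Here $\ff$ is a proper subalgebra of $\su(m)$ acting irreducibly both on $\C^m$ and on $(\su(m)/\ff)^\C$. The classification of the irreducible LY-algebras (\cite{Wolf}; \cite[Theorem 4.1]{BEM1} and \cite{BEM2}) shows that, up to duality, these subalgebras are the following, where $\delta=\kappa-2\gamma_2$:
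\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|c|c}
\ff&V_2&\kappa&\delta\\ \hline
\so(m)&\C^m,\ m\ge3&m&1-2/m\\
\fsp(m/2)&\C^m,\ m\ge4&m&-1-2/m\\
\su(p)\oplus\su(q)&\C^p\otimes\C^q,\ p,q\ge2&2(p^2+q^2)/pq&2/pq\\
\su(p)&S^2\C^p,\ p\ge3&\frac{4(p+1)}{p+2}&\frac4{(p+1)(p+2)}\\
\su(p)&\Lambda^2\C^p,\ p\ge5&\frac{4(p-1)}{p-2}&\frac4{(p-1)(p-2)}\\
\so(10)&\C^{16}&6&1/4\\
E_6&\C^{27}&6&4/27
\end{array}
\]
The column $\kappa$ is the eigenvalue of $C_\ff$ on $\su(m)/\ff$, and $\gamma_2=(1+\dim\ff)/m$ by taking traces. With $t=\kappa/2n$, the condition $\gamma_1+\gamma_2=\kappa$ becomes $\delta=2(1-t)/n$, that is,
\begin{equation}\label{eq:quadratic}
\delta n^2-2n+\kappa=0,
\end{equation}
and $t<1$ means $\delta>0$. This excludes $\fsp(m/2)$. The other cases are as follows.
\begin{itemize}
\item For $\so(m)$, \eqref{eq:quadratic} is $(m-n)^2+(m-3)n^2=0$. So $m=n=3$ (row 7).
\item For $\su(p)\oplus\su(q)$, it is $n^2+p^2+q^2=npq$ (row 6).
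\item For $S^2\C^p$ and $\Lambda^2\C^p$, the number $\xi=n/(p\pm1)$ satisfies $2\xi^2-(p\pm2)\xi+2=0$, so $\xi\in\{\frac12,1,2\}$. This leaves $S^2\C^3$ with $n=2,8$, $\Lambda^2\C^6$ with $n=5$, and $\Lambda^2\C^7$ with $n=3,12$ (rows 8--12).
\item For $\so(10)$ there is no real root. For $E_6$ the roots are $9/2$ and $9$ (row 13).
\end{itemize}
\end{example}

\subsection{Exceptional examples}

\begin{example}\label{ex:exceptional}
In each of rows 15--25, the algebra $\fl$ has a unique subalgebra of index one isomorphic to $\s$, up to automorphisms, and its centralizer is the algebra $\p$ shown \cite{Dyn,Min}. The simple ideals of $\p$ have index one, except in rows 15, 16 and 20, where the index is $8$, $2$ and $3$. The module $\n^\C$ and the equation $\Omega|_\n=\kappa$ are:
\[
\small
\renewcommand{\arraystretch}{1.3}
\begin{array}{r|l|l||r|l|l}
15&7\otimes5&4t+\frac32=8t&21&32\otimes2&\frac{33}2t+\frac32=20t\\
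16&7\otimes8&4t+3=8t&22&27+27^*&\frac{52}3t+\frac23=24t\\
17&2(8_v+8_s+8_c)&7t+1=12t&23&26\otimes7&12t+4=18t\\
18&16+16^*&\frac{45}4t+\frac34=16t&24&27\otimes3+27^*\otimes3^*&\frac{52}3t+\frac83=24t\\
19&\text{three of type }8\otimes2\otimes2&7t+3=12t&25&56\otimes2&\frac{57}2t+\frac32=36t\\
20&26\otimes3&12t+\frac43=18t&&&
\end{array}
\]
In rows 17, 18 and 22 the torus $\p$ contributes $2-(\lambda,\lambda)$, where $\lambda$ is the highest weight for $\s$, because the roots of $\fl$ have squared length $2$. Each equation has its solution in $(0,1)$, and $N=b/t$ is the level in Table \ref{ta:sporadic}.
\end{example}

\subsection{Gluing blocks}

\begin{example}\label{ex:gluing}
Let $\s$ be simple, and let $(\fl_i,\s_i,\p_i)$, $1\le i\le k$, be blocks of level $N$ with given isomorphisms $\s\to\s_i$. Put $b_i=b_{\s_i}$. Suppose that $k,\ell\ge0$, $k+\ell\ge2$ and
\begin{equation}\label{eq:balance}
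b_1+\dots+b_k+\ell=N.
\end{equation}
Embed $\s$ diagonally in all the summands of $\g$, where
\begin{equation}\label{eq:star}
\g=\fl_1\oplus\dots\oplus\fl_k\oplus\s^{\,\ell},\qquad \h=\Delta\s\oplus\p_1\oplus\dots\oplus\p_k .
\end{equation}
This is a standard pair. It is indecomposable, because $\Delta\s$ is simple and has no zero projection. Equation \eqref{eq:balance} is condition (ii) of Theorem \ref{th:reduction}, so the pair is Einstein, with $C=1/N$.

The isomorphisms $\s\to\s_i$ are arbitrary. Since inner automorphisms of $\s_i$ extend to the block, their choice produces only finitely many isomorphism classes of pairs.
\end{example}

\section{Classification}

The blocks are classified first, for $\fl$ classical and then for $\fl$ exceptional. The simple ideals of $\s$ in a block will also be called \emph{shared}.

In the classical case the natural module is decomposed, as in \cite{WZ} and \cite{BEM1}, and the conventions of \S\ref{ss:classical} are kept. Recall from \cite{Dyn} the irreducible complex modules of small Dynkin index. Those of index $1$ are the natural module of $\su(n)$, its dual, and the natural module of $\fsp(n)$. Those of index $2$ are the natural module of $\so(n)$, $n\ge5$, its twists by triality, the spin module of $\so(7)$, and the $7$-dimensional module of $G_2$.

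\begin{lemma}\label{le:split}
Let $(\fl,\s,\p)$ be a block with $\fl$ classical, and let $V=V_1\perp\dots\perp V_r$ with each $V_j$ irreducible for $\fk$ over $\F$. Let $\gamma_j$ be the eigenvalue of $\Omega$ on $V_j$. Then $\gamma_i+\gamma_j=\kappa$ for $i\ne j$, and $\fk=\bigoplus_j\fk_j$ with $\fk_j=\fk\cap\fu(V_j)$.
\end{lemma}

\begin{proof}
Write $\Omega=-\sum e_a^2$, where $\{e_a\}$ is an orthonormal basis for the invariant inner product $Q$ on $\fk$ that defines $\Omega$. For $i\ne j$ the module $\Hom_\F(V_j,V_i)$ lies in $\n$. On it
\[
\Omega f=(\gamma_i+\gamma_j)f+2Sf,\qquad Sf=\sum_ae_afe_a ,
\]
so $S$ is a scalar.

If $\F\ne\C$, each $e_a$ is traceless on each $V_j$. If $\F=\C$, the operators $\sqrt{-1}\,1_{V_j}$ centralize $\fk$, so they lie in $\fk$ and form an orthogonal basis of its centre. In both cases the basis can be chosen with every $e_a$ traceless on $V_i$ or on $V_j$. Hence $\tr S=0$, so $S=0$ and $\gamma_i+\gamma_j=\kappa$.

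Now $S=0$ means that $\sum_ae_a|_{V_i}\otimes e_a|_{V_j}=0$. Take a basis adapted to the kernel of the action on $V_i$. The elements of this basis outside the kernel have linearly independent restrictions to $V_i$, so they vanish on $V_j$. Thus the $Q$-orthogonal complement of that kernel lies in $\fk_i$, and the last assertion follows.
\end{proof}

\begin{theorem}\label{th:classical}
Up to isomorphism, the blocks with $\fl$ classical are those in rows \textup{1--14}.
\end{theorem}

\begin{proof}
Let $\fa$ be a shared ideal. It lies in one of the $\fk_j$, say $\fk_1$. Put $t=t_\fa$ and $\varepsilon=\gamma_1-\kappa/2$. By Theorem \ref{th:index}, the $\fa$-module $V_1$ has index $1$ if $\F\ne\R$, and $V_1^\C$ has index $2$ if $\F=\R$. It has no trivial constituents, by irreducibility. By the same theorem,
\begin{equation}\label{eq:centralizer}
\text{the centralizer of $\fk'\cap\fk_1$ in $\fu(V_1)$ is contained in $\fk_1$.}
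\end{equation}

\emph{The first summand.} If $\F=\HH$, the list of modules of index $1$ gives case (H) of \eqref{eq:five}. If $\F=\C$ it gives (C), since \eqref{eq:centralizer} excludes $\fsp(n)\subset\su(2n)$ for $n\ge2$.

Let $\F=\R$. If $V_1^\C$ is irreducible for $\fa$, then $\fk_1=\fa$, and \eqref{eq:centralizer} forces $\fa=\so(V_1)$. This is (R1). Otherwise $(\fa,V_1)$ is $(\su(n),\C^n)$ with $n\ge3$, or $(\fsp(n),\HH^n)$ with $n\geq 1$, and $\fk'\cap\fk_1$ lies in the centralizer $\fu(1)$ or $\fsp(1)$ of $\fa$. By \eqref{eq:centralizer}, $\fk'\cap\fk_1$ is nonzero, and it is all of $\fsp(1)$ when $\fa=\fsp(n)$, $n\ge2$. In that case $\fsp(1)$ has index $n$, so it is not shared. What remains is (R2), (R3), both subject to \eqref{eq:R23}, and one further case:
\[
\text{(R4)}\qquad \fk_1=\so(4),\quad \fa=\su(2),\quad\kappa=4t .
\]
In (R4) the other simple ideal of $\fk_1$ has coefficient $t$ or $1$ in $\Omega$. So $\gamma_1\ge3t$ and $\varepsilon\ge t$.

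Thus $\varepsilon<0$ for $\F=\HH$, and $\varepsilon>0$ otherwise. If $r\ge3$, Lemma \ref{le:split} would give $\gamma_j=\kappa/2$ for all $j$. Hence $r\le2$. If $r=1$, the block is one of those in Example \ref{ex:one}, because $\fk$ is proper.

\emph{The second summand.} Let $r=2$. Then $\gamma_2-\kappa/2=-\varepsilon$ has the sign opposite to the one just found, so $\fk_2$ contains no shared ideal. Note that $\Omega$ acts as $\kappa$ on the orthogonal complement of $\fk_2$ in $\fu(V_2)$.

Suppose that $\F\ne\R$ and that $\fk_2^\C$ contains a nilpotent operator of complex rank one. By the Jacobson--Morozov theorem, $V_2$ has index $1$ for some $\fsl_2(\C)\subseteq\fk_2^\C$. It then has index $1$ for some simple ideal of $\fk_2$. By irreducibility, this ideal is the full special unitary or a full symplectic algebra of $V_2$.

If $\F=\HH$, take a highest weight vector $v\in V_2$, of weight $\lambda$. The rank one operator $v^2\in S^2V_2=\fsp(V_2)^\C$ has $\Omega$-eigenvalue $2\gamma_2+2(\lambda,\lambda)>\kappa$, so it lies in $\fk_2^\C$. Hence $\fk_2=\fsp(V_2)$, as in Example \ref{ex:two}.

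If $\F=\C$, either $\fk_2=\fu(V_2)$, as in Example \ref{ex:two}, or $\fk_2=\fu(1)\oplus\ff$ with $\ff$ proper in $\su(V_2)$. The Cartan component of $V_2\otimes V_2^*$ has multiplicity one, has a larger Casimir eigenvalue than all the other components, and contains a nilpotent operator of rank one. So either it is all of $(\su(V_2)/\ff)^\C$, or it lies in $\ff^\C$ and $\ff$ is symplectic. Both possibilities are covered by Example \ref{ex:three}.

Finally let $\F=\R$, so that $\kappa>2\gamma_2$. Suppose that there are orthonormal vectors $v,w\in V_2$ with $w\perp\fk_2v$. Then $v\wedge w$ is orthogonal to $\fk_2$. In
\[
\Omega(v\wedge w)=2\gamma_2\,v\wedge w-2\sum_ae_av\wedge e_aw
\]
the last sum is orthogonal to $v\wedge w$. This gives $\kappa=2\gamma_2$, a contradiction. So the group generated by $\fk_2$, which is closed because $\fk_2$ is self-normalizing, is transitive on the unit sphere when $\dim V_2\geq 2$.

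Such groups were classified by Montgomery, Samelson and Borel (see \cite[7.13]{Besse}). Those proper subalgebras of $\so(V_2)$ in their list which contain their own centralizers are the following, with $p\ge2$. In each case an eigenvalue of $\Omega$ on $\so(V_2)/\fk_2$ is given, and it must equal $\kappa$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccc}
\fk_2&\fu(p)&\fsp(p)\oplus\fu(1)&\fsp(p)\oplus\fsp(1)&G_2&\mathfrak{spin}(7)&\mathfrak{spin}(9)\\ \hline
\kappa&2p-2&\frac2p&2p+\frac4p&4&6&9\\
2\gamma_2&2p&2p+1+\frac1p&2p+1+\frac3p&8&\frac{21}2&9
\end{array}
\]
None has $\kappa>2\gamma_2$. Hence $\fk_2=\so(V_2)$ and $\gamma_2=\dim V_2-1$. In case (R4), $\gamma_2\le t<1$ would give $\dim V=5$, contrary to $\dim V\ge7$. The other cases are those of Example \ref{ex:two}.
\end{proof}

For exceptional $\fl$ there is no need to run through the subalgebras. The absence of a primitive invariant of degree four, expressed by Okubo's trace identity \cite{Oku}, determines $\dim\p$ from the types of $\fl$ and $\s$.

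Write $\fk=\bigoplus_\alpha\fk_\alpha$, where the summands are the simple ideals and, if nonzero, the centre. Put $d_\alpha=\dim\fk_\alpha$ and $C_\alpha=C_{\fk_\alpha}$, and let $A_\alpha$ be the eigenvalue of $C_\alpha$ on $\fk_\alpha$. Thus $A_\alpha=0$ for the centre, and $0<A_\alpha\le2h^\vee(\fk_\alpha)$ otherwise.

\begin{lemma}\label{le:traces}
Let $(\fl,\s,\p)$ be a block with $\fl$ exceptional. Then all the shared ideals have the same dual Coxeter number $s$ and the same coefficient $t$, with $\kappa=2st$. Put
\[
u=h-s,\qquad E=\frac{10hs}{h+6}-\dim\s-2 .
\]
Then $u>0$, $E>0$, and
\begin{gather}
\dim\p=tE,\qquad \sum_{\fk_\alpha\subseteq\p}d_\alpha(\kappa-A_\alpha)=4tu,\label{eq:mean}\\
(\kappa-A_\alpha)(h-3A_\alpha)=2(h+6)(1-t)\quad\text{for all }\fk_\alpha\subseteq\p.\label{eq:private}
\end{gather}
\end{lemma}

\begin{proof}
The invariant $\tr(\ad x)^4$ is a multiple of $(x,x)^2$. Evaluating at the coroot of a long root shows that the factor is $h+6$. Let $X=\ad x$ and $Y=\ad y$. Polarization, together with $\tr XYXY=\tr X^2Y^2+\frac12\tr[X,Y]^2$, gives
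\[
3\tr X^2Y^2=(h+6)\bigl((x,x)(y,y)+2(x,y)^2\bigr)+h\,([x,y],[x,y]).
\]
Summing over orthonormal bases, with traces taken on $\fl$,
\[
\tr C_\alpha=2hd_\alpha,\qquad 3\tr C_\alpha C_\beta=(h+6)d_\alpha d_\beta+\delta_{\alpha\beta}\,d_\alpha\bigl(2(h+6)+hA_\alpha\bigr).
\]
The same computation for $\fl$ itself gives $\dim\fl+2=10h^2/(h+6)$.

Write $\Omega=\sum t_\alpha C_\alpha$ and $T=\sum t_\alpha d_\alpha$. Since $\Omega-\kappa$ vanishes on $\n$, one has $\tr C_\alpha(\Omega-\kappa)=d_\alpha A_\alpha(t_\alpha A_\alpha-\kappa)$. That is,
\begin{equation}\label{eq:general}
(h+6)(T+2t_\alpha)+ht_\alpha A_\alpha-6h\kappa=3A_\alpha(t_\alpha A_\alpha-\kappa).
\end{equation}
For a shared ideal $t_\alpha A_\alpha=\kappa$, and \eqref{eq:general} becomes
\begin{equation}\label{eq:shared}
(h+6)(T+2t_\alpha)=5h\kappa .
\end{equation}
So these $t_\alpha$ coincide, and by Theorem \ref{th:index} so do the dual Coxeter numbers. Substituting $T=t\dim\s+\dim\p$ in \eqref{eq:shared} gives $\dim\p=tE$. Subtracting \eqref{eq:shared} from \eqref{eq:general} with $t_\alpha=1$ gives \eqref{eq:private}.

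The sum in \eqref{eq:mean} is $\tr(\kappa-\Omega)=\kappa\dim\fl-2hT$, which equals $4tu$ by \eqref{eq:shared}. Finally $h/s=b_\fa>1$, because a shared ideal $\fa$ acts nontrivially on $\fl/\fa$. So $u>0$, whence $\p\ne0$ and $E>0$.
\end{proof}

\begin{theorem}\label{th:exceptional}
Up to isomorphism, the blocks with $\fl$ exceptional are those in rows \textup{15--25}.
\end{theorem}

\begin{proof}
Let $A$ be the least of the $A_\alpha$ with $\fk_\alpha\subseteq\p$, and put $w=\kappa-A$. By \eqref{eq:mean}, $w\ge4u/E$, with equality if and only if all these $A_\alpha$ coincide. Equation \eqref{eq:private} can be written as
\begin{equation}\label{eq:w}
w(6s-h-3w)=2(1-t)(3sw-h-6).
\end{equation}

Every simple algebra $\fa$ with dual Coxeter number $s$ satisfies $(s+6)(\dim\fa+2)\ge10s^2$. The difference is zero in the exceptional cases, and it is
\[
(n+1)(n-2)(n-3),\qquad \tfrac12(n-1)(n-8)^2,\qquad (n-1)(2n-1)(n+4)
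\]
for $\su(n)$, $\so(n)$, $\fsp(n)$. Since $h>s$, it follows that
\[
12su-(h+6)E=2hs-12s^2+(h+6)(\dim\s+2)>0 .
\]
So the right side of \eqref{eq:w} is positive. Hence $6s-h>3w$, and
\begin{equation}\label{eq:bound}
(6s-h)E>12u .
\end{equation}

The rank of $\s$ is less than that of $\fl$, since $\p\ne0$. For given $h$ and $s$, the conditions $E>0$ and \eqref{eq:bound} bound $\dim\s$ from above. Comparing with the dimensions of the simple algebras of rank at most $7$ leaves no case with $\fl=G_2$, no case with $\s$ non-simple, and exactly the $29$ pairs of types in Table \ref{ta:candidates}. Only numerical conditions are used here, so some of these pairs do not correspond to embeddings.

\begin{table}[ht]
\small
\renewcommand{\arraystretch}{1.35}
\[
\begin{array}{c|c|ccccccccc}
\hline
&\s&G_2&A_3&B_3\\
\fl=F_4&E&8&7&7\\
&P&3&\frac{11}3&\frac{17}{15}\\ \hline
&\s&G_2&A_3&B_3&A_4&D_4&B_4&D_5&F_4&B_5\\
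\fl=E_6&E&\frac{32}3&\frac{29}3&\frac{31}3&\frac{22}3&10&\frac{26}3&\frac{19}3&6&3\\
&P&8&\frac{57}7&\frac{55}{13}&5&2&\frac{12}{11}&1&0&1\\ \hline
&\s&B_3&D_4&B_4&D_5&F_4&B_5&D_6&B_6&E_6\\
\fl=E_7&E&\frac{29}2&15&\frac{29}2&13&\frac{27}2&\frac{21}2&7&\frac52&10\\
&P&\frac{161}{12}&9&\frac{25}4&\frac{14}3&3&\frac{15}4&3&\frac{23}{12}&1\\ \hline
&\s&D_5&F_4&B_5&D_6&B_6&E_6&D_7&E_7\\
\fl=E_8&E&\frac{59}3&21&18&\frac{46}3&\frac{35}3&20&7&15\\
&P&\frac{219}{13}&14&\frac{40}3&\frac{74}7&\frac{237}{29}&8&\frac{29}5&3\\ \hline
\end{array}
\]
\caption{Solutions of \eqref{eq:bound}, with $P$ as in \eqref{eq:P}}\label{ta:candidates}
\end{table}

Suppose that some summand of $\p$ has $A_\alpha\ne A$. Then $A$ and $A_\alpha$ are the two roots of \eqref{eq:private}, so their sum is $\kappa+h/3$. Since $E\le2u$ throughout the table,
\[
A_\alpha=\frac h3+w>\frac h3+\frac{4u}E\ge\frac h3+2 .
\]
For $\fl=F_4,E_6,E_7,E_8$, the simple algebra $\fk_\alpha$ then has dual Coxeter number at least $3,4,5,7$, and so dimension at least $8,14,21,36$. This contradicts $\dim\p<E$, as $E$ is at most $8,\frac{32}3,15,21$.

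Therefore $w=4u/E$. Solving \eqref{eq:w} for $t$ shows that $\dim\p=tE$ equals
\begin{equation}\label{eq:P}
P=\frac{(2u-E)\bigl((h+6)E+12u\bigr)}{12su-(h+6)E}.
\end{equation}
This is a positive integer in thirteen cases. Two of them are $\s=A_4$ and $\s=B_5$ with $\fl=E_6$. There $A=(2sP-4u)/E$ is $3$ and $2$, so $\p$ would be semisimple of dimension $5$ or $1$, which is impossible. The other eleven are the pairs $(\fl,\s)$ of Example \ref{ex:exceptional}. In each of them $\s$ has index one and $P$ is the dimension of its centralizer. So $\p$ is that centralizer.
\end{proof}

In particular, $\s$ is simple in every block. Before the blocks are assembled, row 6 needs some arithmetic.

Reduction modulo $3$ shows that the positive solutions of $n^2+p^2+q^2=npq$ are the triples $(3x,3y,3z)$ with $(x,y,z)$ a \emph{Markov triple}, that is, $x^2+y^2+z^2=3xyz$. The entries of a Markov triple are pairwise coprime \cite{Aig}. Each divides the sum of the squares of the other two, so none is divisible by $3$ or $4$. Put $x'=3yz-x$. Then $xx'=y^2+z^2$, the triple $(x',y,z)$ is again a Markov triple, and $x'$ is coprime to $3x$. In these terms row 6 has
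\begin{equation}\label{eq:markov}
b=2+\frac{x'}x,\qquad N=3+\frac{x'}x+\frac{2x}{x'} .
\end{equation}

\begin{theorem}\label{th:main}
Let $(\g,\h)$ be an indecomposable standard pair with $\g$ not simple. Its LY-algebra is Einstein if and only if the pair is isomorphic to one of the following pairs of Example \ref{ex:gluing}.
\begin{enumerate}
\item[(i)] \textup{(Diagonal type)} $(\s^{\,\ell},\Delta\s)$, with $\s$ simple and $N=\ell\ge2$.

\item[(ii)] \textup{(Pure type)} $(\fl^{\,k}\oplus\s^{\,\ell},\ \Delta\s\oplus\p^{\,k})$, where $(\fl,\s,\p)$ is in Table \ref{ta:families} or \ref{ta:sporadic}, and the integers $k\ge1$, $\ell\ge0$ satisfy $kb+\ell=N$.

\item[(iii)] \textup{(Mixed type)} One of:
\begin{enumerate}
\item[(a)] $\bigl(\fsp(4)\oplus\so(12),\ \Delta\fsp(3)\oplus\fsp(1)\oplus\fsp(1)\bigr)$, from rows \textup{3} and \textup{5}, with $N=15/4$;
\item[(b)] $\bigl(\so(16)\oplus E_7\oplus\so(12),\ \Delta\so(12)\oplus\so(4)\oplus\su(2)\bigr)$, from rows \textup{2} and \textup{21}, with $N=21/5$;
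\item[(c)] $\bigl(\so(16)^{k}\oplus\su(14)^{5-k},\ \Delta\su(8)\oplus\fu(1)^5\oplus\su(3)^{5-k}\bigr)$ for $1\le k\le4$, from rows \textup{4} and \textup{9}, with $N=35/4$.
\end{enumerate}
\end{enumerate}
In all cases $\Ric=\bigl(\frac14+\frac1{2N}\bigr)B$.
\end{theorem}

\begin{proof}
All the listed pairs satisfy \eqref{eq:balance}, so they are Einstein. The Einstein constant comes from \eqref{eq:ricci}.

Conversely, let the pair be Einstein. By Theorems \ref{th:reduction}, \ref{th:classical} and \ref{th:exceptional}, each simple ideal of $\g$ receives exactly one shared ideal of $\h$. Grouping the simple ideals of $\g$ accordingly decomposes the pair. So there is only one shared ideal $\s$, and the pair has the form \eqref{eq:star}, subject to \eqref{eq:balance}. If at most one entry of the tables occurs, this is (i) or (ii).

Suppose that two different entries occur. They have isomorphic $\s$ and the same level $N$. Denote by $N_i$ the level in row $i$. For fixed $n$, each of $N_1$, $N_2$, $N_3$ is strictly decreasing in $m$, so the two entries do not both come from one of these rows.

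\smallskip
\emph{$\s$ exceptional.} The levels are $6,4$ for $G_2$; $9,5$ for $F_4$; $15,\frac{25}4$ for $E_6$; and $\frac{25}3$ for $E_7$. There is no coincidence.

\smallskip
\emph{$\s=\so(n)$, $n\ge7$.} For $n=8$, the levels $10$ and $5$ of rows 17 and 19 are not among the values $N_2=\frac{20}3,\frac{15}4,\dots$. For $n=10$, $N_2\le\frac{35}4<N_{18}$. For $n=12$, $N_2=N_{21}$ exactly when $m=4$. If these blocks occur $k,k'\ge1$ times, then $7k+9k'+5\ell=21$. So $k=k'=\ell=1$, which is (b).

\smallskip
\emph{$\s=\fsp(n)$, $n\ge2$.} For $n=2$, row 2 has level $\frac{10}3$, while $N_3\le\frac{28}9$. For $n\ge3$,
\[
N_5-N_3|_{m=1}=\frac{2(n-3)(2n+1)}{3(n+1)} .
\]
So $n=3$ and $m=1$. The equation $5k+10k'+4\ell=15$ then gives (a).

\smallskip
\emph{$\s=\su(n)$, and row 6 does not occur.} For $n=2$, rows 1 and 3 have $(b,N)=(\frac32,\frac52)$, so \eqref{eq:balance} prevents them from occurring together; row 8 has level $5$. For $n=3$ the levels are $\frac{10}3,\frac{50}{21},4,10,5$. For $n=4$ they are $\frac{17}4,\frac{17}6,\frac{119}{52}$ from row 1 and $\frac92,\frac{21}8$ from row 2. For $n\ge5$,
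\[
N_1\le n+\frac1n<n+1-\frac2n=N_4 .
\]
The levels in rows 10, 12 and 13 exceed $N_4$, whereas $N_9=N_4$ for $n=8$. In that case $7(k+k')+4\ell=35$ with $k+k'\ge2$. So $k+k'=5$ and $\ell=0$, which is (c).

\smallskip
\emph{Row 6 occurs.} Here $n=3x$. Every $nb_i$ is an integer, and hence so is $nN$. By \eqref{eq:markov}, $x'$ divides $6x^2$, so $x'\in\{1,2\}$. The numbers $x$ and $x'$ determine $\{y,z\}$. The two values of $x'$ give the same level only if $x=1$, and $x=x'=1$ contradicts $x+x'=3yz$. So the other entry is not in row 6.

If $x=1$, then $N=6$, which is not among the levels found above for $n=3$. Let $x\ge2$, so that $x'<x$. Rows 12 and 13 are excluded because $x\ne3,4$. Row 4 is excluded because the denominator of $N_4$ is divisible by $3$ and that of $N$ is not. For row 1, the equality $nN(mn+1)=(n+m)(n^2+1)$ gives $nN\equiv m\pmod n$, while \eqref{eq:markov} gives $nN\equiv3x'\pmod n$. So $m=3x'$. But then $N_1<1+n/m=1+x/x'<N$, a contradiction.
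\end{proof}

A direct sum of standard pairs is Einstein if and only if the summands are Einstein with the same constant. Also, in each pair of Theorem \ref{th:main} the subalgebra $\h$ is its own normalizer, so it generates a closed subgroup. This yields the geometric form of the result.

\begin{corollary}
The simply connected standard homogeneous Einstein manifolds $G/H$ are exactly the products of spaces with a common Einstein constant, each of which either has $G$ simple, and so is covered by the classification of Wang and Ziller \textup{\cite{WZ}}, or is defined by a pair in Theorem \ref{th:main}. \qed
\end{corollary}

\section*{Concluding remarks}

For the sporadic blocks, Table \ref{ta:sporadic} gives all the solutions of $kb+\ell=N$. Rows 15, 23 and 24 occur in no Einstein pair, and row 21 occurs only in the mixed case (b).

Among the families, row 1 has $N-b=(n^2-m^2)/(mn+1)$, and it occurs exactly when this number is an integer. Row 4 always occurs, with $(k,\ell)=(1,n-1)$ and, for even $n$, with $(k,\ell)=(\frac n2+1,0)$. In row 5 the condition is that $3(n-2k)/(n+1)$ be $0$, $1$ or $2$. Rows 2 and 3 lead to Diophantine equations of the kind studied in \cite{NR,Nik}; there is a solution with $\ell=0$ whenever $1/t$ is an integer.

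The proof of Theorem \ref{th:main} shows that row 6 can occur only for $x'\in\{1,2\}$. These values single out the Fibonacci and Pell branches of the Markov tree. By \eqref{eq:markov}, the solutions are $(k,\ell)=(1,2x+1)$ and $(x+1,0)$ for $x'=1$, and $(k,\ell)=(1,x+1)$ for $x'=2$. The triple $(1,1,1)$ gives, up to a finite covering, the standard Einstein manifold
\[
\frac{SU(12)\times SU(3)\times SU(3)}{\Delta SU(3)\times U(1)\times SU(3)\times SU(3)} .
\]
Row 6 is a counterpart of the Wang--Ziller family in $\su(n+pq)$, whose equation is $p^2+q^2+1=npq$.

Finally, the constructions of \cite{BEM1} reappear in the tables. Rows 15, 16, 20 and 23 come from the Tits construction, rows 21 and 25 from symplectic triple systems, and rows 6--13 from irreducible LY-algebras with special linear envelope. It is the tensor product family $\fsl(V_1)\otimes\fsl(V_2)$ of that paper that produces the Markov equation.

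\end{document}
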